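# Intersective polynomial differences: a power saving of order $k^{-3}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $h$ be an intersective polynomial of degree $k\ge2$. We prove that a subset of $\{1,\dots,N\}$ with no nonzero difference $h(t)$ has size $O_h(N^{1-c/k^3})$, where $c>0$ is absolute. The best previous exponent for general $h$ was doubly exponentially small in $k$. We also show that no general exponent can exceed $O(k^{-3/2}\sqrt{\log k})$.

## 1. Introduction

A polynomial $h\in\mathbb Z[x]$ is *intersective* if it has a root modulo every positive integer. A set is *$h$-free* if no two distinct elements differ by $h(t)$ for an integer $t\ge1$. Let $r_h(N)$ be the largest size of an $h$-free subset of $\{1,\dots,N\}$, and let $k=\deg h$.

**Previous results.** Using work of Lucier [8], Lê [7] proved that every relatively dense subset of the primes, or of the Chen primes, has a nonzero difference that is a value of $h$. The bounds of Rice [11] and Arala [2] for $r_h(N)$ imply this for reasons of density alone. Following Green and Sawhney [5], Adajar et al. [1] obtained $r_h(N)\ll N\exp(-c_{h,\mu}(\log N)^\mu)$ for all $\mu<1/2$.

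The best general bound is in two preprints of OpenAI [9, 10]:
$$r_h(N)\ll_h N^{1-c_k}\qquad\text{for some }c_k>0.$$
The exponent produced in [10] is less than $1/L!$, where $L>50k2^k$. In particular it is less than $\exp(-2^k)$; see [3, §1] for the computation when $k=3$. For the single polynomial $x^3$, Fan, Lott, Magyar, Matolcsi and Ruzsa [3] obtained the saving $1/60-\varepsilon$.

**New results.**

**Theorem 1.** *There is an absolute constant $c>0$ such that every intersective $h$ of degree $k\ge2$ satisfies*
$$r_h(N)\ll_h N^{1-c/k^3}.$$

In particular, for large $N$, Lê's conclusion holds for every subset of the primes or Chen primes up to $N$ of relative density at least $N^{-c/(2k^3)}$.

**Theorem 2.** *There is an absolute constant $C$ such that, for every large $k$, some intersective $h$ of degree $k$ satisfies*
$$r_h(N)\gg_h N^{1-Ck^{-3/2}\sqrt{\log k}}.$$

Thus the best exponent valid in degree $k$ decays polynomially in $k$, and faster than the $1/k$ suggested by the greedy construction. Our constant $c$ is very small. The improvement is in the dependence on $k$, and we do not improve the exponent $1/60$ for cubes.

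**Method and credit.** The framework comes from [9, 10]: reflection-positive laws on tuples, Fourier lifts, and a signed kernel realizing the law of one pair. Lemmas 3.1, 3.2 and 5.1, and the kernel in Section 6, are versions of constructions there. We prove everything we use from that framework. We also use Lucier's auxiliary polynomials [8] and Rice's restriction to nonsingular arguments [11].

There are three new steps.

1. We average over a random $p$-adic depth. This handles small primes with a tuple length independent of $k$. Related geometric weights are used for cubes in [3].
2. For primes of size $k^{O(1)}$, the graph of polynomial differences can be too sparse for dense graph counting. There we use long cycles, rewire one edge, and interpolate between many reflections.
3. We charge the depth at $p$ according to the multiplicity of a $p$-adic root. Our minor arc estimate permits this because it uses all the coefficients of the auxiliary polynomial.

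Write $e(x)=e^{2\pi ix}$, and let $q(\zeta)$ be the denominator of $\zeta\in\mathbb Q/\mathbb Z$. Besides the classical bounds of Gauss and Weil and the large sieve, we use one external result.

**Wooley's theorem** ([13, Theorem 1.6], with $\tau=1/(10k^2)$ and $\delta=1/10$). *Let $k\ge2$ and let $Y$ be large in terms of $k$. If*
$$\Big|\sum_{1\le t\le Y}e(\alpha_1t+\dots+\alpha_kt^k)\Big|\ge Y^{1-1/(10k^2)},$$
*then some $1\le q\le Y^{1/10}$ satisfies $\|q\alpha_i\|_{\mathbb R/\mathbb Z}\le Y^{1/10-i}$ for $1\le i\le k$.*

We may assume that $h$ has positive leading coefficient.

## 2. Reflection positivity

Our label spaces $\Omega$ are finite or profinite, and functions on them are locally constant. A *law* is a probability measure.

Let $U=\mathbb Z/404\mathbb Z$. A *half* is an arc $H$ of $202$ consecutive elements. It is exchanged with its complement by a reflection $a\mapsto c-a$ with $c$ odd. Put $g(a)=a+2$ for even $a$, and $g(a)=a-2$ for odd $a$. The map $g$ commutes with these reflections.

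Let $V=U^s$ and $n=|V|$, with $g$ acting coordinatewise. Distinguish the slots
$$u=(0,\dots,0),\qquad v=g(u).$$
A *mirror* $(j,H)$ determines the set $V^+=\{w:w_j\in H\}$ and the corresponding reflection $r$ of the $j$th coordinate. For $x\in\Omega^V$ put $x^+=x|_{V^+}$ and $x^-=(x\circ r)|_{V^+}$. A complex measure $\sigma$ on $\Omega^V$ gives a form
$$\sigma[\phi,\psi]=\int\phi(x^+)\overline{\psi(x^-)}\,d\sigma .$$
A nonnegative measure is *reflection positive* (RP) if this form is positive semidefinite for every mirror. RP measures are reflection invariant. Sums and tensor products of RP measures are RP.

For real functions $F_w$ write $\sigma((F_w))=\int\prod_wF_w(x_w)\,d\sigma$, and write $\sigma(F)$ when every $F_w$ equals $F$. For RP $\sigma$ put $\|F\|_\sigma=\sigma(F)^{1/n}$. The following is the chessboard estimate [4].

**Lemma 2.1.** *Let $\sigma$ be RP. Fix $j$, and let $x^a$ be the restriction of $x$ to the fibre $\{w_j=a\}$. For real functions $G_a$ and $F_w$,*
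$$\Big|\int\prod_{a\in U}G_a(x^a)\,d\sigma\Big|\le\prod_{a\in U}\Big(\int\prod_{b\in U}G_a(x^b)\,d\sigma\Big)^{1/|U|},\tag{1}$$
$$|\sigma((F_w))|\le\prod_w\|F_w\|_\sigma.\tag{2}$$

*Proof.* Give $G_a$ the weight $\varepsilon$ plus its factor on the right of (1). Among all assignments of these functions to the fibres, with repetition allowed, maximize the absolute value of the integral divided by the product of the weights. By Cauchy–Schwarz, reflecting either half of a maximizer onto the other half gives a maximizer. We can therefore repeatedly double a run of equal entries until the assignment is constant. So the maximum is at most $1$. Let $\varepsilon\to0$. Applying (1) in each direction in turn gives (2). ∎

Let $\Lambda$ be RP on $\Omega'^V$, and let $\sigma$ be a law on $\Omega^V$ whose single-slot marginals are all equal. For real $F$ on $\Omega\times\Omega'$, let $\bar F=\mathbb E_xF(x,\cdot)$ be the average under that marginal. Then
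$$|(\sigma\otimes\Lambda)(F)|\le\mathbb E_x\Lambda(F(x,\cdot)),\tag{3}$$
$$(\sigma\otimes\Lambda)(F)\ge\Lambda(\bar F)\qquad\text{if $\sigma$ is RP}.\tag{4}$$
Indeed, (3) follows from (2) and Hölder's inequality. For (4), apply (2) to $\sigma\otimes\Lambda$ with $F$ in one slot and $\bar F$ in the others. Taking $\sigma$ in (3) to be uniform on sign vectors with product $1$ gives
$$\|F\|_\Lambda^n+\|G\|_\Lambda^n\le\tfrac12\big(\|F+G\|_\Lambda^n+\|F-G\|_\Lambda^n\big).\tag{5}$$

The *$j$th standard mirror* is $(j,\{-201,\dots,0\})$. It separates $u$ from $v$. Write $E\prec_jP$ if, for this mirror, $P$ is positive semidefinite and
$$|E[\phi,\psi]|^2\le P[\phi,\phi]\,P[\psi,\psi]\qquad\text{for all }\phi,\psi.$$
Equivalently, the block matrix $\left(\begin{smallmatrix}P&E\\E^*&P\end{smallmatrix}\right)$ is positive semidefinite. Hence $\prec_j$ is preserved by sums and tensor products.

Let $\mathrm{fold}_j\sigma$ be the image of $\sigma$ when $x^-$ is replaced by $x^+$, and put $\mathcal D_j\sigma=\mathrm{fold}_j\sigma-\sigma$. For nonnegative reflection-invariant $\sigma$,
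$$(\mathcal D_j\sigma)[\phi,\phi]=\tfrac12\int|\phi(x^+)-\phi(x^-)|^2\,d\sigma\ge0.\tag{6}$$

## 3. Laws on $\mathbb F_p^V$

In this section implied constants depend only on $s$. A measure is *invariant* if it is unchanged by adding the same element to all coordinates. Let $T\ge0$ be a function on $\mathbb F_p$ of mean $1$, with Fourier transform normalized by $\widehat T(0)=1$. A law is *good* if $T(x_v-x_u)>0$ almost surely.

Fix a reflection-invariant directed graph on $V$. A *box* is a set $B=\prod B_j$, where each $B_j$ is $U$ or a half. Let $\mu_B$ be the law on $\mathbb F_p^B$ with density proportional to
$$\prod_{w\to w'\text{ in }B}T(y_{w'}-y_w).$$
In both applications the normalizing constant will be close to $1$.

For $I\subseteq\{1,\dots,s\}$ define an invariant, reflection-invariant law $\nu_I$ as follows.

- For $j\notin I$, let $B_j=U$ and $\pi_j=\mathrm{id}$.
- Independently for $j\in I$, choose a uniformly random half $B_j$. Then choose a map $\pi_j:U\to B_j$ with probability proportional to
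$$\exp\Big(\sum_{\{a,b\},\,a\ne b}\beta(a-b)1_{\pi_j(a)=\pi_j(b)}\Big),\qquad \beta(t)=\frac1t+\frac1{404-t}\quad(0<t<404).$$
- Put $\pi=\prod\pi_j:V\to B$. Sample $y\sim\mu_B$ and output $x=y\circ\pi$.

**Lemma 3.1.** *There is an absolute constant $C_*$ with the following property. Suppose that, for every box $B$ and mirror $(j,H)$ with $B_j=U$,*
$$\mu_B[\phi,\phi]\ge-\theta\int|\phi|^2\,d\mu_{B^+},\qquad B^+=B\cap V^+.\tag{7}$$
*If $W\ge0$ and $W(I\cup\{j\})\ge C_*\theta W(I)$ whenever $j\notin I$, then $\sum_IW(I)\nu_I$ is RP.*

*Proof.* We first show that the law of the random map $\pi_j$, viewed as a matrix indexed by its two halves $(\pi^+,\pi^-)$, is strictly positive definite. Take $H=\{0,\dots,201\}$. Up to multiplication on both sides by the same positive diagonal matrix, this matrix is
$$\exp\Big(\sum_{a,b\in H}\beta(a+b+1)1_{\pi^+(a)=\pi^-(b)}\Big).$$
The matrix $(\beta(a+b+1))$ is the sum of a Hilbert matrix and its reversal, so it is positive definite. The exponent is therefore an inner product $\langle\iota(\pi^+),\iota(\pi^-)\rangle$ with $\iota$ injective. The kernel $\exp\langle\cdot,\cdot\rangle$ is strictly positive definite on distinct vectors, which proves the claim.

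Now fix a mirror $(j,H)$ and a set $I\not\ni j$. Condition on the halves and maps in the coordinates of $I$. These determine $B$ and $\pi$ for $\nu_I$; put $\phi_\pi(y^+)=\phi(y^+\circ\pi)$. By (7), the contribution of $\nu_I$ to the quadratic form is at least $-\theta\int|\phi_\pi|^2d\mu_{B^+}$.

For $\nu_{I\cup\{j\}}$, condition also on the $j$th half and on $y$, and use strict positive definiteness. Retain only the term in which that half is $H$ and $\pi_j|_H=\mathrm{id}$. This gives a contribution of at least $C_*^{-1}\int|\phi_\pi|^2d\mu_{B^+}$. Sum over $I$. ∎

Write $W_\epsilon(I)=\epsilon^{|I|}(1-\epsilon)^{s-|I|}$.

**Lemma 3.2 (dense case).** *For $s\ge40$ there is a constant $C(s)$ such that the following holds. Let $K\ge2$ and $p>K^{C(s)}$. Suppose that $T\le2K$ and $|\widehat T(\xi)|\le4K/\sqrt p$ for $\xi\ne0$. Then there are an invariant RP law $\lambda$ and an invariant good law $\gamma$ with $\|\lambda-\gamma\|_{TV}\le2p^{-4}$ and*
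$$\mathbb E_\gamma\Big|\mathbb E_\gamma\big[e(\xi x_w/p)\mid (x_{w'})_{w'\ne w}\big]\Big|\le p^{-1/5}\qquad(\xi\ne0,\ w\in V).\tag{8}$$

*Proof.* Join $w\to w'$ if $w'_j=g(w_j)$ for more than $s/2$ indices $j$. This graph has no loops or 2-cycles. If $\Phi$ does not depend on $y_{w'}$ and $\Psi$ does not depend on $y_w$, then under uniform measure
$$|\mathbb E\,(T(y_{w'}-y_w)-1)\Phi\Psi|\le4Kp^{-1/2}\|\Phi\|_2\|\Psi\|_2 .$$
Every other edge factor omits $w$ or $w'$, and so can be absorbed into $\Phi$ or $\Psi$. We may thus delete edges one at a time, with error factor $K^{O(1)}p^{-1/2}$. For large $C(s)$ this has three consequences.

- Deleting all edges shows that each normalizing constant is $1+O(p^{-1/3})$.
- Deleting the edges that cross a mirror leaves a squared modulus. This proves (7) with $\theta=p^{-1/3}$.
- Deleting the edges at $w$ gives $|\int e(\xi x_w/p)\psi\,d\nu_\emptyset|\le p^{-1/3}$ whenever $|\psi|\le1$ and $\psi$ does not depend on $x_w$.

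Take $\epsilon=p^{-1/4}$ and $\lambda=\sum W_\epsilon(I)\nu_I$, which is RP by Lemma 3.1. The law $\nu_I$ is good when $|I|<s/2$. The other terms have total mass at most $(2p^{-1/8})^s\le p^{-4}$. Replace each of those $\nu_I$ by $\nu_\emptyset$ to obtain $\gamma$. The left side of (8) is at most $p^{-1/3}+s\epsilon\le p^{-1/5}$. ∎

The next lemma needs no upper bound on $T$.

**Lemma 3.3 (sparse case).** *Let $s>100$ and let $p$ be large in terms of $s$. Suppose that $|\widehat T(\xi)|\le\theta$ for $\xi\neq0$, where $p^{-1/2}\le\theta\le2p^{-1/22}$. Use the graph $w\to g(w)$. Then (7) holds with $2\theta$ in place of $\theta$, and $\nu_\emptyset$ is good.*

*Moreover, for $1\le|I|\le100$ there is an invariant good law $\nu_I'$ such that, for every $j\notin I$,*
$$\nu_I'-\nu_I=E+E',\qquad E\prec_j4\theta\,\mathcal D_j\nu_I,\qquad\|E'\|_{TV}\ll p^{-3}.\tag{9}$$
*Here $E$ and $E'$ are invariant. They may depend on $j$, but $\nu'_I$ does not.*

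*Proof.* Fix $B$ and a mirror $(j,H)$ with $B_j=U$. Let $\partial$ consist of those $w\in B^+$ for which $g(w_j)$ or $g^{-1}(w_j)$ lies outside $H$. The graph on $B^+$ is a disjoint union of paths. Each path contains at most two points of $\partial$, and if it contains two, they are $100$ steps apart. Hence the marginal of $\mu_{B^+}$ on $\partial$ has density $1+O(p\theta^{100})=1+O(p^{-3})$. Dividing $\mu_{B^+}$ by this density gives a law $\tilde\mu$ whose marginal on $\partial$ is exactly uniform.

For a directed partial matching $\mathcal M$ between $\partial$ and $r\partial$, put
$$d\mu_{\mathcal M}=\prod_{(w\to w')\in\mathcal M}T(y_{w'}-y_w)\,d\tilde\mu(y^+)\,d\tilde\mu(y^-).$$
This is a law with both half-marginals equal to $\tilde\mu$. The operator connecting the two boundaries is, up to a permutation of coordinates, a tensor product of convolutions and averages. It has norm at most $\theta$ on functions of mean zero. With means and variances taken under $\tilde\mu$, it follows that
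$$|\mu_{\mathcal M}[\phi,\psi]-\mathbb E\phi\,\overline{\mathbb E\psi}|\le\theta\sqrt{\operatorname{Var}\phi\,\operatorname{Var}\psi}.\tag{10}$$
The crossing edges in $B$ form such a matching $\mathcal M$, and $\mu_B=(1+O(p^{-3}))\mu_{\mathcal M}$ pointwise. This proves (7) with $2\theta$. By (6) it also gives
$$\tfrac12\int|\phi(y^+)-\phi(y^-)|^2d\mu_B\ge(1-O(p^{-3}))(1-\theta)\operatorname{Var}\phi\ge\tfrac12\operatorname{Var}\phi .\tag{11}$$

To define $\nu_I'$, choose $B$ and $\pi$ as for $\nu_I$, but change the graph on $B$ before sampling $y$. Delete the edge leaving $\pi u$ and the edge entering $\pi v$, if present, and insert the edge $\pi u\to\pi v$. The resulting law is good.

For $j\notin I$ we have $(\pi u)_j=0$ and $(\pi v)_j=2$. So for the $j$th standard mirror, this change only replaces $\mathcal M$ by another matching $\mathcal M'$. The new law of $y$ is $(1+O(p^{-3}))\mu_{\mathcal M'}$. By (10) and (11),
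$$\mu_{\mathcal M'}-\mu_{\mathcal M}\prec_j4\theta\,\mathcal D_j\mu_B.$$
Compose with $\pi$, which commutes with this reflection, and average over $B$ and $\pi$. This gives (9). ∎

## 4. An inequality on $\widehat{\mathbb Z}=\prod_p\mathbb Z_p$

Fix an integer $C_0\ge\max(3,C(40))$, and put $s=4000(2C_0+1)$. From now on **$s$ and $n$ are absolute constants**. Put $K=\max(k,K_0)$, where $K_0$ is a sufficiently large absolute constant. Implied constants in this section are absolute.

### Local data

For each prime $p$, fix a root $z_p\in\mathbb Z_p$ of $h$, of multiplicity $m=m_p$. Put
$$c_p=h^{(m)}(z_p)/m!,\qquad\kappa=\kappa_p=\operatorname{ord}_pm,\qquad d_p=\gcd(m,p-1).$$
The irreducible factor of $h$ that vanishes at $z_p$ is coprime to $h^{(m)}$. Bézout's identity therefore shows that $c_p$ is a unit for all large $p$. Choose $P_1>K^{C_0}+K^{C(s)}$, sufficiently large in terms of $h$. In particular, $c_p$ and the leading coefficient of $h$ are units for $p>P_1$.

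For a *depth* $\ell\ge0$ put
$$f_{p,\ell}=\begin{cases}2\ell+2k+\operatorname{ord}_pc_p,&p\le P_1,\\2\ell,&p>P_1,\end{cases}\qquad a_{p,\ell}=mf_{p,\ell}+\operatorname{ord}_pc_p,$$
$$h_{p,\ell}(t)=p^{-a_{p,\ell}}h(z_p+p^{f_{p,\ell}}t)\in\mathbb Z_p[t].$$
The *digit group* is $\Omega_p=\mathbb Z/p^{2\kappa+1}\mathbb Z$. Note that $a_{p,\ell}+2\kappa+1\le a_{p,\ell+1}$. A digit is *admissible* at depth $\ell$ if it is the residue of some $h_{p,\ell}(t)$ with $\operatorname{ord}_ph_{p,\ell}'(t)=\kappa$.

We choose a density $T$ on $\Omega_p$ supported on admissible digits.

- If $p\le P_1$, then $h_{p,\ell}(t)\equiv c_p^*t^m\pmod{p^{2k}}$, where $c_p^*$ is the unit part of $c_p$. Let $T$ be the density of $c_p^*t^m$ for a uniform unit $t$. If $p\nmid m$, then $T\le2K$, and the Gauss sum bound gives $|\widehat T(\xi)|\le\theta_p:=2d_p/\sqrt p$ for $\xi\ne0$.
- If $p>P_1$, let $T$ be the density of $h_{p,\ell}(t)$, with $t\in\mathbb F_p$ uniform subject to $h_{p,\ell}'(t)\ne0$. Then $T\le2K$, and Weil's bound gives $|\widehat T(\xi)|\le4K/\sqrt p$ for $\xi\ne0$.

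Next we choose an invariant RP law $\lambda_p$ and an invariant good law $\gamma_p$ on $\Omega_p^V$.

**Small primes: $p\mid m_p$ or $p\le d_p^2K^{1/5}$.** Let $\lambda_p$ be uniform, and let $\gamma_p=T(x_v-x_u)\lambda_p$. For every standard mirror, $\gamma_p$ has uniform half-marginals. Cauchy–Schwarz for covariances therefore gives
$$\gamma_p-\lambda_p\prec_j\mathcal D_j\lambda_p.\tag{12}$$

**Medium primes: all other $p\le K^{C_0}$.** Here $p>d_p^2K^{1/5}\ge d_p^{11/5}$, so $\theta_p\le2p^{-1/22}$ and $\theta_p\le2K^{-1/10}$. Apply Lemma 3.3, and put $W=W_{4C_*\theta_p}$ and $\lambda_p=\sum W(I)\nu_I$. For complex variables $z=(z_I)_{1\le|I|\le100}$ define
$$\gamma_p(z)=\lambda_p+\sum_{1\le|I|\le100}z_IW(I)(\nu_I'-\nu_I)+\sum_{|I|>100}W(I)(\nu_\emptyset-\nu_I).$$
Then $\gamma_p=\gamma_p(1,\dots,1)$ is a good law.

**Primes $K^{C_0}<p\le P_1$.** Apply Lemma 3.2 on $U^{40}$, and extend each configuration constantly in the other $s-40$ directions. The extension of $\lambda$ is RP, since $x^+=x^-$ for mirrors in those directions.

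**Primes $p>P_1$.** Apply Lemma 3.2 on $V$. Only in this case do the laws depend on the depth. We suppress this dependence in the notation.

### Averaging over the depth

Put $\rho_p=p^{-1/(Km_p)}$ for $p\le K^{C_0}$, and $\rho_p=p^{-2}$ otherwise. Given a law $\sigma$ on $\Omega_p^V$, possibly depending on the depth, define a law $\sigma^\sharp$ on $\mathbb Z_p^V$ as follows. Choose the depth $\ell$ with probability $(1-\rho_p)\rho_p^\ell$, choose digits $y\sim\sigma$, and put
$$x_w=x+p^{a_{p,\ell}}(y_w+p^{2\kappa+1}t_w).$$
Here the *base point* $x$ and the *tails* $t_w$ are independent and uniform in $\mathbb Z_p$.

Extend $\sharp$ linearly to complex measures. It preserves RP and $\prec_j$: condition on $\ell$ and $x$, and integrate out the tails. Define
$$\Lambda=\bigotimes_p\lambda_p^\sharp,\qquad\Gamma=\bigotimes_p\gamma_p^\sharp,\qquad\|F\|=\|F\|_\Lambda.$$
Each function depends on finitely many primes, so in this section we may take the products to be finite.

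**Lemma 4.1.** *Let $\sigma,\tau$ be invariant laws on $\Omega_p^V$, with $\tau$ RP. For every RP measure $\Lambda'$ and real $F$,*
$$|(\sigma^\sharp\otimes\Lambda')(F)|\le\rho_p^{-1}(\tau^\sharp\otimes\Lambda')(F).$$

*Proof.* Let $F_\ell$ be the average of $F$ over cosets of $p^{a_{p,\ell}}\mathbb Z_p$, and let $N_\ell=\mathbb E_x\Lambda'(F_\ell(x,\cdot))$. Conditional on depth $\ell$, the form with $\tau$ is at least $N_\ell$, by (4). In the form with $\sigma$ we may replace $F$ by $F_{\ell+1}$, so its absolute value is at most $N_{\ell+1}$, by (3). Sum with the geometric weights. ∎

**Lemma 4.2.** *Fix $j$. For each $p$, let $\lambda_p'$ be an invariant measure of mass $\eta_p$ such that both $\lambda_p'$ and $\lambda_p-\lambda_p'$ are RP. Let $E_p\prec_j\mathcal D_j\lambda_p'$. Let $E_p'$ be invariant, with $\|E_p'\|_{TV}\le\epsilon_p$ at every depth. Suppose that*
$$\sum_p\eta_p(\rho_p^{-1}-1)\le\delta,\qquad\sum_p\epsilon_p/\rho_p\le\delta.\tag{13}$$
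*Then $\Sigma=\bigotimes(\lambda_p+E_p+E_p')^\sharp$ satisfies*
$$|\Sigma((F_w))|\le e^{2\delta}\prod_w\|F_w\|,\qquad|\Sigma(F)-\Lambda(F)|\le(e^{2\delta}-1)\|F\|^n.$$

*Proof.* All fibres in direction $j$ have the same distribution under $\lambda_p'$, since the reflections act transitively on $U$. Let $\mathrm{col}_j\lambda_p'$ be obtained by copying one fibre to all the others. This measure is RP. In direction $j$ the two halves agree, and in the other directions positivity is inherited from $\lambda_p'$. Put
$$\Lambda^c=\bigotimes(\lambda_p-\lambda_p'+\mathrm{col}_j\lambda_p')^\sharp,\qquad\Lambda^f=\bigotimes(\lambda_p-\lambda_p'+\mathrm{fold}_j\lambda_p')^\sharp.$$

*Step 1.* Pass from $\Lambda$ to $\Lambda^c$ one prime at a time. The factors at the other primes are always RP, and we omit them from the notation. If $\eta_p>0$, put $\sigma=\eta_p^{-1}\mathrm{col}_j\lambda_p'$. Two applications of Lemma 4.1 give
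$$\eta_p\sigma^\sharp(F)-(\lambda_p')^\sharp(F)\le\eta_p(1-\rho_p)\sigma^\sharp(F)\le\eta_p(\rho_p^{-1}-1)\lambda_p^\sharp(F).$$
Hence $\Lambda^c(F)\le e^\delta\Lambda(F)$.

*Step 2.* In the mixture $\Lambda^f$, condition on the depths, the base points, the set $S$ of primes at which the folded term is selected, and the digits at $S$. The remaining digits and the tails have an RP law. Apply (1) to them in direction $j$. Then apply Hölder's inequality to the average over the conditioning.

In the factor belonging to a given fibre, both its functions and its digits at $S$ are copied to every fibre. Folding does not change the distribution of a single fibre. So the average of this factor is $\Lambda^c$ evaluated on the copied functions. By (2) and Step 1,
$$|\Lambda^f((F_w))|\le\prod_w\|F_w\|_{\Lambda^c}\le e^\delta\prod_w\|F_w\|.$$

*Step 3.* Let $\Sigma_0=\bigotimes(\lambda_p+E_p)^\sharp$. Expanding the products gives $\Sigma_0\prec_j\Lambda^f$ and $\Sigma_0-\Lambda\prec_j\Lambda^f-\Lambda$. By Step 2,
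$$|\Sigma_0((F_w))|\le e^\delta\prod_w\|F_w\|,\qquad|\Sigma_0(F)-\Lambda(F)|\le(e^\delta-1)\|F\|^n.$$
The same argument applies to every subset of the primes.

*Step 4.* Consider the term of $\Sigma$ that uses $E_p'$ exactly for $p\in S$. Fix the depths, base points and digits at $S$, and integrate out the tails at $S$. Apply Step 3 outside $S$, and then Hölder's inequality. The measures $|E_p'|$ are invariant, so they have uniform marginals. This gives the bound
$$e^\delta\prod_{p\in S}\epsilon_p\prod_w\Big[\Big(\bigotimes_{p\in S}\iota_p^\sharp\otimes\bigotimes_{p\notin S}\lambda_p^\sharp\Big)(F_w)\Big]^{1/n},$$
where $\iota_p$ is the RP law under which all digits are equal and uniform. By Lemma 4.1, this is at most $e^\delta\prod_{p\in S}(\epsilon_p/\rho_p)\prod_w\|F_w\|$. The sum over $S\ne\emptyset$ is at most $e^\delta(e^\delta-1)\prod_w\|F_w\|$. ∎

**Proposition 4.3.** *For real locally constant functions on $\widehat{\mathbb Z}$,*
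$$|\Gamma((F_w))|\le2\prod_w\|F_w\|,\qquad\Gamma(F)\ge\tfrac12\|F\|^n.$$

*Proof.* Define $\Gamma_z$ by using $\gamma_p(z)$ in place of $\gamma_p$ at every medium prime. Fix $j$, and consider the polydisc
$$|z_I|\le K^{1/20}\quad(j\notin I),\qquad|z_I|\le K^{-2C_0}\quad(j\in I).\tag{14}$$
We claim that Lemma 4.2 applies to $\Gamma_z$ throughout (14), with $\delta=1/10$.

At small primes take $\lambda_p'=\lambda_p$ and $E_p'=0$, using (12). For $p>K^{C_0}$ take $\lambda_p'=E_p=0$ and $\epsilon_p=2p^{-4}$. At medium primes take
$$\lambda_p'=4K^{1/20}\theta_p\sum_{I\not\subseteq\{j\}}W(I)\nu_I.$$
The prefactor is at most $8K^{-1/20}\le1/2$, so both $\lambda_p'$ and $\lambda_p-\lambda_p'$ are RP by Lemma 3.1. Also $\eta_p\ll K^{1/20}\theta_p^2$.

Let $E_p$ collect the parts $E$ in (9) for $I\not\ni j$, with their coefficients $z_IW(I)$. By (6), $E_p\prec_j\mathcal D_j\lambda_p'$. The rest of $\gamma_p(z)-\lambda_p$ has total variation
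$$\ll K^{1/20}p^{-3}+K^{-2C_0}+\theta_p^{100}\ll p^{-2}.$$
Since $\rho_p\ge1/2$ for $p\le K^{C_0}$, the second sum in (13) is $O(K^{-1/5})$.

For the first sum, every $p\le K^{C_0}$ satisfies
$$\rho_p^{-1}-1\ll\frac{\log K}{Km_p},\qquad\frac{\eta_p}{m_p}\ll K^{1/5}\frac{d_p}p.$$
The latter is immediate when $p\mid m_p$. Otherwise it follows from $\eta_p\ll K^{1/5}d_p^2/p$ and $d_p\le m_p$.

The distinct multiplicities $m_p$ have sum at most $k$, so there are at most $\sqrt{2K}$ of them. By the divisor bound, $d_p$ takes at most $K^{1/2+o(1)}$ values. Since $p\equiv1\pmod{d_p}$, each value contributes $O(\log K)$ to $\sum_{p\le K^{C_0}}d_p/p$. The first sum in (13) is therefore at most $K^{-3/10+o(1)}$. This proves the claim when $K_0$ is large.

Put $\Pi=\prod_w\|F_w\|$. The polynomial $\Phi(z)=\Gamma_z((F_w))$ is bounded by $e^{1/5}\Pi$ on each of the $s$ polydiscs (14). For a multi-index $\alpha$, averaging over $j$ shows that some $j$ has $\sum_{I\ni j}\alpha_I\le100|\alpha|/s$. Cauchy's estimate on that polydisc bounds the coefficient of $z^\alpha$ by
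$$e^{1/5}\Pi\,K^{-|\alpha|/20+100(2C_0+1)|\alpha|/s}=e^{1/5}\Pi\,K^{-|\alpha|/40}.$$
The number of variables is absolute. So $|\Phi(1,\dots,1)-\Phi(0)|\le\Pi/10$ when $K_0$ is large. Both assertions now follow from Lemma 4.2 at $z=0$. ∎

## 5. Fourier lifts

**Lemma 5.1.** *Let $B\subset\mathbb Z$ lie in an interval of length $Y\ge Q^3$, where $Q\ge1$. Put*
$$F(x)=\frac1Y\sum_{t\in B}\ \sum_{q(\zeta)\le Q}e(\zeta(x-t)),\qquad x\in\widehat{\mathbb Z}.$$
*Then $\|F\|_{L^{2r}}\ll_{r,\varepsilon}Q^\varepsilon$ for every positive integer $r$ and every $\varepsilon>0$.*

*Proof.* Write $F=\sum_{q\le Q}F_q$ according to the denominator. Fix $R\le Q^r$, and condition on the $p$-adic coordinates of $x$ for $p\mid R$. Factor $q=q'q''$, where all primes of $q'$ divide $R$ and $(q'',R)=1$. The divisor formula for Ramanujan sums gives
$$F_q(x)=\sum_{d\mid q'}\mu(q'/d)\,\frac dY\sum_{\substack{t\in B\\t\equiv x\ (d)}}\ \sum_{q(\zeta)=q''}e(\zeta(x-t)).$$
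For fixed $d$, orthogonality and the large sieve show that the conditional mean squares of the $d$-terms, summed over $q''$, are at most
$$(d/Y)^2(Y/d+1+Q^2)(Y/d+1)\ll1.$$
There are $O((QR)^\varepsilon)$ choices of $q'$ and $d$. Hence the conditional mean of $\sum_qF_q^2$ is $O(Q^\varepsilon)$, after renaming $\varepsilon$. Iterating, with $R$ the product of the preceding denominators, gives $\mathbb E(\sum_qF_q^2)^r\ll Q^\varepsilon$.

A product $F_{q_1}\cdots F_{q_{2r}}$ has mean zero unless every prime dividing some $q_i$ divides at least two of them. It therefore suffices to show that, for such tuples and nonnegative $b_q$,
$$\sum b_{q_1}\cdots b_{q_{2r}}\ll Q^\varepsilon\Big(\sum_qb_q^2\Big)^r.$$
Only $O(Q^\varepsilon)$ integers up to $Q$ have a given radical. Grouping by radicals thus reduces us to squarefree $q_i$. Write $q_i=\prod_{S\ni i}q_S$, where $S\subseteq\{1,\dots,2r\}$ and $|S|\ge2$. Sum over each $q_S$ in turn, using $\sum_x\prod_{i\in S}|f_i(x)|\le\prod_{i\in S}\|f_i\|_{\ell^2}$. The divisor bound finishes the proof. ∎

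From now on, implied constants may depend on $h$, and $N$ is large. Let $A\subseteq\{1,\dots,N\}$ be $h$-free. For an interval $J$ define the real function
$$F_J(x)=\frac1{|J|}\sum_{y\in A\cap J}\ \sum_{q(\zeta)\le N^{1/4}}e(\zeta(x-y)).$$
Let $x_0$ be an integer, and suppose that $Mq(\zeta)\le N^{1/4}$. Summing over the $M$ solutions of $M\xi=\zeta$ shows that the Fourier coefficient of $t\mapsto F_J(x_0+Mt)$ at $\zeta$ is
$$\frac M{|J|}\sum_{t:\ x_0+Mt\in A\cap J}e(-\zeta t).\tag{15}$$

## 6. Cancellation on the distinguished pair

Put $X=N^{1/k}$ and $D=N^{1/(100K^3)}$. Define the *cost* of a depth vector $(\ell_p)$ by
$$\mathcal L=\prod_{p\le K^{C_0}}p^{\ell_p/m_p}\prod_{p>K^{C_0}}p^{\ell_p}.$$
By the choice of $\rho_p$, the Euler product for $\mathbb E\mathcal L^{1/(2K)}$ converges. Hence
$$\mathbb P(\mathcal L>D^K)\ll D^{-1/2}.\tag{16}$$

Fix depths with $\mathcal L\le D^K$, and a positive integer $R\le D$. Let $\mathcal S$ be the set of primes that are at most $P_1$, have positive depth, or divide $R$. Put
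$$M=\prod_{p\in\mathcal S}p^{a_{p,\ell_p}+2\kappa_p+1}.\tag{17}$$

**Lemma 6.1.** *Let $J\subseteq(0,N]$ have length at least $N^{0.99}$, with left and right halves $J_0,J_1$. Condition $\Gamma$ on these depths and on all the residues $x_w\bmod M$. Let $x_0,x_1\in[0,M)$ represent the residues of $x_u,x_v$, and put $G_i(t)=F_{J_i}(x_i+Mt)$. Under the conditional law,*
$$|\mathbb E\,F_{J_0}(x_u)F_{J_1}(x_v)|\ll D^{-1/6}(1+\|G_0\|_{L^2}\|G_1\|_{L^2}).$$

*Proof.* **The auxiliary polynomial.** For $p\in\mathcal S$ the digit difference $y_v-y_u$ is admissible. Let $t_p$ witness this. Put $L=\prod_{p\in\mathcal S}p^{f_{p,\ell_p}+\kappa_p+1}$. Choose $t_*\in[0,L)$ congruent to $z_p+p^{f_{p,\ell_p}}t_p$ modulo each of these prime powers. Define
$$P(t)=\frac{h(t_*+Lt)-(x_1-x_0)}M=\sum_{i=0}^kb_it^i.$$
Taylor expansion at $t_p$ shows that $P\in\mathbb Z[t]$, and that $P$ has degree exactly one modulo each $p\in\mathcal S$. Modulo every other prime it has degree $k$. Also
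$$L\ll R\prod_pp^{3\ell_p}\le D\mathcal L^{3k}\le X^{1/25},\qquad M\ll L^k\ll N^{1/25},\qquad|b_i|\ll b_k\asymp L^k/M.$$

Put $Z=|J|/M+1$, and let $Y$ be the largest real solution of $P(Y)=Z$. Then $b_kY^k\asymp Z$ and $X^{0.95}\ll Y\ll X$. On $[0,Y]$, both the size and the total variation of $P'$ are $O(Z/Y)$.

Let $\Delta_i=\gcd(b_i,\dots,b_k)$, so that $\Delta_1=1$. For $p\le P_1$, the number $h^{(m_p)}(t_*)/m_p!$ has the same valuation as $c_p$. Hence
$$\operatorname{ord}_pb_{m_p}=m_p(\kappa_p+1)-2\kappa_p-1=O(1).$$
So the primes $p\le K^{C_0}$ with $m_p\ge i$ contribute $O(1)$ to $\Delta_i$. At the other primes we use the fact that $\Delta_i$ divides $L^k$ times the leading coefficient of $h$. By the definition of $\mathcal L$,
$$\Delta_i\ll D^k\mathcal L^{3ki}\le X^{i/25}\ll Y^{i/20}.\tag{18}$$

**The kernel.** Put $\Xi=(x_v-x_u-x_1+x_0)/M$ and $\chi(\zeta)=\mathbb Ee(\zeta\Xi)$. The components $\Xi_p$ are independent.

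For $p\in\mathcal S$, the component $\Xi_p$ is uniform, and $P$ preserves uniform measure on $\mathbb Z_p$. For $p\notin\mathcal S$, the density of $\Xi_p$ has period $p$ and is supported on residues $P(t)$ with $p\nmid P'(t)$. By Hensel's lemma, in both cases $\Xi_p$ has the law of $P(t)$, where $t$ has a density $\omega_p$ of period $p$. Here $0\le\omega_p\le p$, and $\omega_p=1$ for $p\in\mathcal S$.

The coefficient $\chi(\zeta)$ vanishes unless $q(\zeta)$ is squarefree and coprime to $M$. By (8),
$$|\chi(\zeta)|\le q(\zeta)^{-1/5}.\tag{19}$$

Let $\omega(t)=\sum_{d\le D}\mu^2(d)\prod_{p\mid d}(\omega_p(t)-1)$. Its $d$th term has period $d$ and size at most $d$. Define
$$S(\vartheta)=\sum_{1\le t\le Y}P'(t)\omega(t)e(\vartheta P(t)),\qquad S_0(\vartheta)=\sum_{q(\zeta)\le D}\chi(\zeta)\sum_{0\le y\le Z}e((\vartheta-\zeta)y).$$
We claim that
$$\sup_\vartheta|S(\vartheta)-S_0(\vartheta)|\ll ZD^{-1/6}.\tag{20}$$
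Call $\vartheta$ *major* if $\vartheta=\zeta+\xi$ with $q(\zeta)\le Y^{1/5}$ and $|\xi|\le Y^{1/5}/Z$. Note that $D\le X^{1/400}$ and $Z\gg Y^2$.

**Major arcs.** Split the $d$th term of $S$ into classes modulo $dq(\zeta)$, and compare each sum with an integral. Since $|P(0)|\ll Z/Y^k$, this gives
$$S(\vartheta)=\chi_D(\zeta)\int_0^Ze(\xi y)\,dy+O(D^3ZY^{-3/5}),\qquad\chi_D(\zeta)=\mathbb E_{t\in\widehat{\mathbb Z}}\,\omega(t)e(\zeta P(t)).$$
All the other fractions in $S_0$ are at distance at least $Y^{1/5}/Z$ from $\vartheta$. Therefore
$$S_0(\vartheta)=1_{q(\zeta)\le D}\,\chi(\zeta)\int_0^Ze(\xi y)\,dy+O(D^2ZY^{-1/5}).$$

Only terms with $d\mid q(\zeta)$ contribute to $\chi_D(\zeta)$. If the radical of $q(\zeta)$ is at most $D$, then $\chi_D(\zeta)=\chi(\zeta)$. If a prime of $\mathcal S$ divides $q(\zeta)$, both quantities vanish.

For $p\notin\mathcal S$, the uniform mean of a nontrivial character of $\mathbb Z_p$ at $P(t)$ has size at most $k/\sqrt p$. For conductor $p$ this is Weil's bound. For higher conductors, only the at most $k$ residue classes with $p\mid P'(t)$ contribute. So in the remaining case, since $P_1$ is large,
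$$|\chi_D(\zeta)|\le\prod_{p\mid q(\zeta)}(p^{-1/5}+2kp^{-1/2})\le D^{-1/6}.$$
Together with (19), this proves (20) on the major arcs.

**Minor arcs.** Here $|S_0|\ll D^2ZY^{-1/5}\ll Z/D$. Suppose that $|S(\vartheta)|>Z/D$. By partial summation there are $d\le D$, $-d<t_0\le0$ and $Y_1\le Y$ such that
$$\Big|\sum_{1\le t\le Y_1}e(\vartheta P(t_0+dt))\Big|\gg Y/D^4.$$
In particular $Y_1\gg Y/D^4$. Since $D^4\le X^{1/(25k^2)}$, Wooley's theorem applies. It gives $q\le Y^{1/10}$ with
$$\|q\vartheta\tilde b_i\|_{\mathbb R/\mathbb Z}\ll D^{4k}Y^{1/10-i}\qquad(1\le i\le k),$$
where the $\tilde b_i$ are the coefficients of $P(t_0+dt)$.

Now $d^kb_i$ is an integer combination of $\tilde b_i,\dots,\tilde b_k$ with coefficients $O(d^k)$, and $D^{5k}\le X^{1/40}$. Thus $q'=qd^k\le Y^{1/6}$ satisfies
$$\|q'\vartheta b_i\|_{\mathbb R/\mathbb Z}\le Y^{1/6-i}\qquad(1\le i\le k).$$
Write $q'\vartheta=a/b_k+O(Y^{1/6-k}/b_k)$ with $a\in\mathbb Z$. Then $\|b_ia/b_k\|_{\mathbb R/\mathbb Z}\ll Y^{1/6-i}$.

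Suppose that the reduced denominator of $a/b_k$ divides $\Delta_{i+1}$, where $i\ge1$. Then (18) forces $b_ia/b_k$ to be an integer, so that denominator divides $\Delta_i$. By downward induction it divides $\Delta_1=1$. Hence $\|q'\vartheta\|_{\mathbb R/\mathbb Z}\ll Y^{1/6}/Z$, and $\vartheta$ is major. This contradiction completes the proof of (20).

**Conclusion.** Let $B_i=\{t:x_i+Mt\in A\cap J_i\}$. Then $B_1-B_0\subseteq[0,Z]$. Since $A$ is $h$-free, $B_1-B_0$ contains no $P(t)$ with $t\ge1$.

Integrate $S-S_0$ against $\sum_{t_0\in B_0,\,t_1\in B_1}e(\vartheta(t_0-t_1))$. The contribution of $S$ is zero, and this trigonometric polynomial has $L^1$ norm $O(Z)$ by Parseval's identity. From (20) and (15) we obtain
$$\sum_{q(\zeta)\le D}\chi(\zeta)\widehat G_0(-\zeta)\widehat G_1(\zeta)\ll D^{-1/6}.$$
By translation invariance, the expectation in the lemma is the same sum taken over all $\zeta$. By (19), the omitted terms contribute at most $D^{-1/5}\|G_0\|_{L^2}\|G_1\|_{L^2}$. ∎

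## 7. Proof of Theorem 1

Put $\alpha=|A|/N$.

**Lower bound.** By (4), $\|F_{(0,N]}\|\ge\alpha$. By Hölder's inequality and Lemma 5.1, $\|F_J\|\le\|F_J\|_{L^n}\le N^{o(1)}$ whenever $|J|\ge N^{3/4}$.

Start with $J=(0,N]$. While $|J|\ge N^{0.99}$, pass to a half $J'$ of $J$ if
$$\|F_{J'}\|^n>(1+24^{-n})\|F_J\|^n.$$
If the length falls below $N^{0.99}$, then $\alpha^n(1+24^{-n})^{0.01\log_2N}\le N^{o(1)}$. This is a power saving with an absolute exponent, and we are done.

Otherwise the process stops at an interval $J$ with $|J|\ge N^{0.99}$ and $\|F_J\|\ge\alpha$. Write $F_{J_0}=F_J+G$ and $F_{J_1}=F_J-G$. By (5), $\|G\|\le\|F_J\|/24$. Multilinearity and Proposition 4.3 give
$$\mathcal T:=\int F_{J_0}(x_u)F_{J_1}(x_v)\prod_{w\ne u,v}F_J(x_w)\,d\Gamma\ \ge\ \tfrac14\alpha^n.\tag{21}$$

**Upper bound.** By (16), Hölder's inequality and Lemma 5.1, the depths with $\mathcal L>D^K$ contribute at most $N^{o(1)}D^{-1/4}$ to $\mathcal T$.

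Fix any other depth vector, and let $M_0$ be the modulus (17) for $R=1$. Condition on the residues $x_w^0\in[0,M_0)$ of all the $x_w$, and write $x_w=x_w^0+M_0t_w$. Put $Q=D^{1/(24n)}$. For $w\ne u,v$, let $G_w(t)=F_J(x_w^0+M_0t)$, and let $G_w^Q$ be its part with denominators at most $Q$. By (15) and Lemma 5.1, the Fourier coefficients of $G_w^Q$ are $O(1)$, and $\|G_w^Q\|_{L^{2n}}\le N^{o(1)}$.

Consider the functions $\mathbb E[e(\zeta t_w)\mid(t_{w'})_{w'\ne w}]$. They vanish unless $q(\zeta)$ is squarefree and coprime to $M_0$, because the tails are independent. They are bounded by $1$, so (8) and independence across primes bound their $L^2$ norms by $q(\zeta)^{-1/10}$. They are orthogonal for different $\zeta$, because a common translation by $t$ preserves the law and multiplies them by $e(\zeta t)$. Therefore
$$\big\|\mathbb E[(G_w-G_w^Q)(t_w)\mid(t_{w'})_{w'\ne w}]\big\|_{L^2}\le Q^{-1/10}\|G_w\|_{L^2}.$$

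Replace the $G_w$ by the $G_w^Q$ one at a time. Given the depths, each residue $x_w^0$ is uniform. So Hölder's inequality and Lemma 5.1 bound the total error, averaged over the residues, by $N^{o(1)}Q^{-1/10}$.

Now expand $\prod_{w\ne u,v}G_w^Q(t_w)$ into at most $Q^{2n}$ terms $\prod_we(\zeta_wt_w)$, with bounded coefficients. A term contributes zero unless each $q(\zeta_w)$ is squarefree and coprime to $M_0$. In that case put $R=\prod_wq(\zeta_w)\le D$. The term is then determined by the residues of the $x_w$ modulo the corresponding modulus (17), so Lemma 6.1 applies. The average of $\|G_0\|_{L^2}\|G_1\|_{L^2}$ over those residues is at most $\|F_{J_0}\|_{L^2}\|F_{J_1}\|_{L^2}\le N^{o(1)}$.

Altogether,
$$|\mathcal T|\le N^{o(1)}\big(D^{-1/4}+Q^{-1/10}+Q^{2n}D^{-1/6}\big)\le N^{o(1)}D^{-1/(240n)}.$$
With (21), this gives
$$\alpha\le N^{-1/(24000n^2K^3)+o(1)}.$$
Since $K\le K_0k$, and $n$ and $K_0$ are absolute, Theorem 1 follows. ∎

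## 8. Proof of Theorem 2

We use digit restrictions together with a rank function, in the spirit of Ruzsa [12] and Krachun [6].

Let $\mathcal P$ consist of the first $r$ odd primes, where $r$ is maximal subject to $k':=\sum_{p\in\mathcal P}(p-1)\le k$. Then $r\asymp\sqrt{k/\log k}$. Put $M=\prod_{p\in\mathcal P}p$ and
$$h(x)=(Mx+1)^{k-k'}\prod_{p\in\mathcal P}\Big(\frac Mpx-1\Big)^{p-1}.$$
At every prime, some $M/p$ is a unit, so $h$ is intersective. For $t\ge1$ we have $h(t)\ge t^k$. Put $i_p(t)=\operatorname{ord}_p(Mt/p-1)$. Fermat's little theorem gives
$$h(t)\equiv p^{(p-1)i_p(t)}\pmod{p^{(p-1)i_p(t)+1}}\qquad(p\in\mathcal P).\tag{22}$$

Let $X=N^{1/k}$, and let $L_p$ be least with $p^{L_p}\ge X^{1/r}$. By the Chinese remainder theorem, at most one integer $t\in[1,X]$ has $i_p(t)\ge L_p$ for every $p\in\mathcal P$. Call it *exceptional*.

For an integer $x\ge0$, let $x_{p,i}$ be its base-$p$ digit in position $(p-1)i$. Let $E$ be the periodic set on which $x_{p,i}\ne p-1$ for all $p\in\mathcal P$ and $0\le i<L_p$. Since $\sum_p1/(p\log p)$ converges, $E$ has density
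$$\prod_{p\in\mathcal P}(1-1/p)^{L_p}\gg_kX^{-C'/r},$$
with $C'$ absolute. The function
$$\operatorname{rk}(x)=\sum_{p\in\mathcal P}\ \sum_{0\le i<L_p}x_{p,i}\,p^{L_p-1-i}$$
takes $O_k(X^{1/r})$ values.

Add $h(t)$ to some $x\in E$, and use (22). If $i_p(t)\ge L_p$, the $p$-part of the rank is unchanged. Otherwise the digit with index $i_p(t)$ increases by one and the earlier digits are unchanged, so the $p$-part strictly increases. Hence $\operatorname{rk}(x+h(t))>\operatorname{rk}(x)$ for every nonexceptional $t\le X$.

By averaging, some level set of the rank in $E$ has $\gg_kNX^{-(C'+1)/r}$ elements among some $N$ consecutive integers. At most one value of $h$ occurs as a difference in this set. The graph of a single difference is bipartite, so we can remove that difference while keeping at least half the elements. After translation we obtain an $h$-free subset of $\{1,\dots,N\}$ of size $\gg_kN^{1-(C'+1)/(kr)}$. Since $kr\asymp k^{3/2}/\sqrt{\log k}$, Theorem 2 follows. ∎
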